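\documentclass[11pt]{article}
\usepackage[a4paper,margin=2cm]{geometry}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}

\begin{document}

\title{\sc Order isomorphisms between cones of JB-algebras:\\ a short proof}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Van Imhoff and Roelands showed that an order isomorphism between cones of atomic JBW-algebras acts coordinatewise on the one-dimensional direct summands and linearly on the remaining part. We give a short proof that does not appeal to any linearity theorem for ordered vector spaces. It uses the quadratic representation twice: to show that parallel extreme half-lines have parallel images, and to draw a parabola of extreme vectors through each non-central atom. Their linearity criterion for general JB-algebras then follows in a few lines.
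\end{abstract}

\section{Introduction}

An order isomorphism between cones is only required to respect the partial order, yet for many cones it is forced to respect addition as well. The first results of this kind concern the causal order of Minkowski space and are due to Alexandrov and Ov\v{c}innikova and to Zeeman, see \cite{A,Z}. Noll and Sch\"affer \cite{NS} treated cones of any dimension that are the sum of their engaged extreme rays, and Moln\'ar \cite{M} treated the cone of positive operators on a complex Hilbert space. Lemmens, van Gaans and van Imhoff \cite{LGI} found a common generalization of the last two results.

Building on \cite{LGI}, van Imhoff and Roelands \cite[Theorem~3.8]{IR} determined the order isomorphisms $f\colon M_+\to N_+$ between cones of atomic JBW-algebras. Such an algebra splits as $M=M_D\oplus M_E$, where $M_D$ is a sum of copies of $\R$ indexed by the central atoms $p$, and their theorem states that
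\[
f\Big(\sum_p x_pp+x_E\Big)=\sum_p f_p(x_p)\sigma(p)+U_yJx_E .
\]
Here $\sigma$ is a bijection between the central atoms, the $f_p$ are order isomorphisms of $\R_+$, $y$ is positive and invertible, and $J$ is a Jordan isomorphism. From this they derived a criterion for linearity on cones of JB-algebras without ideals of codimension one \cite[Theorem~4.6]{IR}. The purpose of this paper is to give a short proof of both theorems.

The first theorem underlies the description by Roelands and Wortel \cite{RW2} of the order isomorphisms between effect algebras of atomic JBW-algebras. By other methods, related results were obtained by Mori \cite{Mo} for von Neumann algebras, by El Khatiri \cite{EK} for $C^*$-algebras, and by \v{S}emrl \cite{S} for effects on real and complex Hilbert spaces. These settings do not include general spin factors or the exceptional factor. Walsh \cite{W} studied automatic linearity in complete order unit spaces through the geometry of the state space.

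The work closest to ours is \cite{NS,LGI,IR}, and we keep its outline. The order theoretic description of extreme half-lines, the parallelogram identity, and the use of a linear relation among extreme vectors go back to \cite{NS}. The passage from finite sums to suprema appears in \cite{M,LGI}. The splitting of $M$ and the identification of the disengaged atoms with the central ones are from \cite{IR}. Our contribution is to replace the three laborious steps by direct arguments.

In Section 3 we treat atomic JBW-algebras. The hardest step of the existing proof is that parallel extreme half-lines have parallel images. In \cite[Lemma~3.3]{LGI}, which follows \cite[Lemma~1]{NS}, this requires a case analysis of three half-lines and their transversals. Here it comes from applying one positive operator to one inequality, Lemma~\ref{l:parallel}. The inequality expresses a fact familiar from Minkowski space, that the past of a light ray determines its direction. Next, \cite{IR} shows that non-central atoms are engaged by diagonalizing sums of two atoms and passing to limits. Here the required relation is the vanishing of the third difference of a quadratic polynomial, Lemma~\ref{l:parabola}. These two lemmas lead quickly to the description of $f$, Theorem~\ref{t:atomic}, with no distinction between types or ranks of factors.

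In Section 4 we deduce the criterion for JB-algebras, Theorem~\ref{t:jb}. The proof in \cite{IR} uses an induction over monotone closures, based on Pedersen's up-down theorem and the Kaplansky density theorem. We replace it by a single passage to the limit.

\section{Preliminaries}

\subsection{Partially ordered vector spaces}

Let $X$ and $Y$ be partially ordered vector spaces with cones $X_+$ and $Y_+$. An \emph{order isomorphism} $f\colon X_+\to Y_+$ is a bijection such that $x\le w$ if and only if $f(x)\le f(w)$. It satisfies $f(0)=0$ and preserves suprema taken in the cones. We call $f$ \emph{linear} if it is the restriction of a linear map. A non-zero $r\in X_+$ is an \emph{extreme vector} if the order interval $[0,r]$ is contained in $\R_+r$. It is \emph{engaged} if it is a linear combination of extreme vectors outside $\R_+r$, and \emph{disengaged} otherwise.

\subsection{JB-algebras}

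All JB-algebras have a unit $e$, and our reference for their theory is \cite{AS}. A JB-algebra $A$ is an order unit space whose norm is the order unit norm of $e$. The interior $A_+^\circ$ of its cone consists of the order units, which are the positive invertible elements. The \emph{quadratic representation}
\[
U_ax:=2a\circ(a\circ x)-a^2\circ x
\]
is a positive linear map, with inverse $U_{a^{-1}}$ if $a$ is invertible \cite[Lemma~1.23, Theorem~1.25]{AS}.

Let $M$ be a JBW-algebra, that is, a JB-algebra which is a dual space. For its $\sigma$-weak topology the cone is closed, multiplication is separately continuous, and bounded increasing nets converge to their suprema \cite[Propositions~2.4 and 2.5, Corollary~2.17]{AS}. For a projection $p$ we write $p^\perp:=e-p$. If $c$ is a central projection, then $U_cx=c\circ x$ and $M=U_cM\oplus U_{c^\perp}M$, with coordinatewise product and order. Every $\sigma$-weakly closed ideal is of the form $U_cM$ for such a $c$ \cite[Propositions~2.39 and 2.41]{AS}.

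An \emph{atom} is a minimal non-zero projection, and $M$ is \emph{atomic} if there is an atom below each non-zero projection. For a projection $p$ and $x\ge0$ we have $U_{p^\perp}x=0$ if and only if $U_px=x$, and for an atom $p$ we have $U_pM=\R p$ \cite[Proposition~1.38, Lemma~3.29]{AS}. Hence
\begin{equation}\label{e:kernel}
\{x\in M_+\colon U_{p^\perp}x=0\}=\R_+p\qquad\mbox{for every atom }p.
\end{equation}
The following consequences of spectral theory are well known, and we include the proof.

\begin{lemma}\label{l:spectral}
Let $M$ be an atomic JBW-algebra.
\begin{enumerate}[(i)]
\item For non-zero $r\in M_+$ the following are equivalent: $r$ is a multiple of an atom, $r$ is extreme, and $[0,r]$ is totally ordered.
\item Every $x\in M_+$ is the supremum of the finite, possibly empty, sums of extreme vectors in $[0,x]$ that are dominated by $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
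$(i)$ Positive multiples of atoms are extreme by \eqref{e:kernel}, and $[0,r]$ is totally ordered if $r$ is extreme. Suppose that $[0,r]$ is totally ordered. Then the spectrum of $r$ has only one non-zero point, as otherwise two functions of $r$ with disjoint supports would give incomparable elements of $[0,r]$. So $r=\lambda p$ for a projection $p$. This projection is an atom, since $\lambda q$ and $\lambda(p-q)$ are incomparable for any projection $0<q<p$.

$(ii)$ Let $w$ be an upper bound of these sums. Every projection is the $\sigma$-weak sum of a maximal orthogonal family of atoms below it. Hence $w$ dominates every positive linear combination of projections that is dominated by $x$. By the spectral theorem \cite[Theorem~2.20]{AS}, $x$ is a norm limit of such combinations, so $x\le w$.
\end{proof}

\subsection{Linear order isomorphisms}

Wright and Youngson \cite[Theorem~4]{WY} proved that a unital surjective linear isometry between JB-algebras is a Jordan isomorphism. As in \cite[Proposition~2.3]{LRW}, it follows that a linear order isomorphism $T\colon A\to B$ between JB-algebras has the form
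\begin{equation}\label{e:linear}
T=U_yJ,\qquad\mbox{with $y\in B_+^\circ$ and $J\colon A\to B$ a Jordan isomorphism.}
\end{equation}
Indeed, $Te$ is an order unit, so $y:=(Te)^{1/2}$ is invertible. Then $U_{y^{-1}}T$ is a unital linear order isomorphism, and therefore an isometry.

\section{Order isomorphisms on atomic JBW-algebras}

Throughout this section $M$ and $N$ are atomic JBW-algebras.

\subsection{Engaged and disengaged atoms}

We begin by finding a linear relation for each non-central atom.

\begin{lemma}\label{l:parabola}
An atom $p\in M$ is disengaged if and only if it is central. If $p$ is not central, then there are extreme vectors $r_1,r_2,r_3\notin\R p$ such that
\begin{equation}\label{e:relation}
p+r_2=r_1+r_3.
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $p$ is central. An extreme vector $r\notin\R p$ satisfies $0\le U_pr\le r$, so $U_pr\in\R r\cap\R p=\{0\}$. Since $U_pp=p$, the atom $p$ is not in the span of these vectors.

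Suppose that $p$ is not central. Then $\R p$ is not an ideal, so $a\circ p\notin\R p$ for some $a\in M$. Consider
\[
\gamma(t):=U_{e+ta}\,p=p+2t\,a\circ p+t^2U_ap .
\]
For all small $t>0$ the map $U_{e+ta}$ is a linear order isomorphism, so $\gamma(t)$ is extreme. Moreover, $\gamma(t)\notin\R p$ for all small $t>0$, because $(\gamma(t)-p)/t\to 2a\circ p$. As $\gamma$ has degree at most two, its third difference vanishes:
\[
p+3\gamma(2t)=3\gamma(t)+\gamma(3t).
\]
For small $t>0$ this is \eqref{e:relation}, and it shows that $p$ is engaged.
\end{proof}

Let $\D_M$ be the set of disengaged, or equivalently central, atoms. They are pairwise orthogonal, since the product of two of them is a projection below both. Their supremum is thus their $\sigma$-weak sum $c$, which is central by separate continuity. The \emph{disengaged part} and the \emph{engaged part} of $M$ are $M_D:=U_cM$ and $M_E:=U_{c^\perp}M$. Defining $x_p\in\R$ by $p\circ x=x_pp$, we can write every $x\in M$ as
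\[
x=\sum_{p\in\D_M}x_pp+x_E\qquad\mbox{with }x_E\in M_E .
\]
The order on a direct sum is coordinatewise, so for $x\in M_+$ the components are given by
\begin{equation}\label{e:components}
x_p=\max\{t\ge0\colon tp\le x\}\qquad\mbox{and}\qquad x_E=\max\{w\in(M_E)_+\colon w\le x\}.
\end{equation}

\subsection{Images of extreme half-lines}

The point of the next lemma is that $\sigma$ does not depend on $x$.

\begin{lemma}\label{l:parallel}
Let $f\colon M_+\to N_+$ be an order isomorphism. There is a bijection $\sigma$ from the atoms of $M$ onto the atoms of $N$ such that
\[
f(x+\R_+p)=f(x)+\R_+\sigma(p)\qquad\mbox{for all $x\in M_+$ and all atoms $p\in M$.}
\]
\end{lemma}

\begin{proof}
Let $x\in M_+$. By Lemma~\ref{l:spectral}$(i)$, the points $w\ge x$ for which $[x,w]$ is totally ordered make up the half-lines $x+\R_+p$, with $p$ an atom. Two such points different from $x$ lie on the same half-line if and only if they are comparable. This description only involves the order, so there is a bijection $\sigma_x$ between the atoms such that $f(x+\R_+p)=f(x)+\R_+\sigma_x(p)$.

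Put $\sigma:=\sigma_0$, fix an atom $p$, and let $q:=\sigma_x(p)$. For every $n\in\mathbb{N}$ there are $s,t\ge0$ such that
\[
n\sigma(p)=f(tp)\le f(x+tp)=f(x)+sq .
\]
Applying $U_{q^\perp}$ gives $0\le nU_{q^\perp}\sigma(p)\le U_{q^\perp}f(x)$ for all $n$. Hence $U_{q^\perp}\sigma(p)=0$, and $\sigma(p)=q$ by \eqref{e:kernel}.
\end{proof}

Combining the two lemmas gives additivity in the direction of each engaged atom.

\begin{lemma}\label{l:additive}
Let $f$ and $\sigma$ be as in Lemma~\ref{l:parallel}, and let $p\in M$ be an engaged atom. Then
\[
f(u+r)=f(u)+f(r)
\]
for every $r\in\R_+p$ and every finite sum $u$ of extreme vectors. Moreover, $\sigma(p)$ is engaged.
\end{lemma}

\begin{proof}
For $x\in M_+$ put $\Delta(x):=f(x+r)-f(x)$. Let $q\ne p$ be an atom and $t\ge0$. In the identity
\[
\Delta(x+tq)-\Delta(x)=\big(f(x+r+tq)-f(x+r)\big)-\big(f(x+tq)-f(x)\big)
\]
the left side lies in $\R\sigma(p)$ and the right side in $\R\sigma(q)$, by Lemma~\ref{l:parallel}. So both sides vanish, and $\Delta$ is invariant under adding extreme vectors outside $\R p$. By \eqref{e:relation} we then also have
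\[
\Delta(x+tp)=\Delta(x+tp+tr_2)=\Delta(x+tr_1+tr_3)=\Delta(x).
\]
Thus $\Delta$ is invariant under adding any extreme vector, and $\Delta(u)=\Delta(0)=f(r)$.

Taking $r=p$ and $u=r_2$ gives $f(p)=f(r_1+r_3)-f(r_2)$. By Lemma~\ref{l:parallel} the left side is a non-zero multiple of $\sigma(p)$ and the right side is a linear combination of other atoms, so $\sigma(p)$ is engaged.
\end{proof}

\subsection{The form of the order isomorphisms}

We can now prove \cite[Theorem~3.8]{IR}.

\begin{theorem}[van Imhoff, Roelands]\label{t:atomic}
For every order isomorphism $f\colon M_+\to N_+$ between cones of atomic JBW-algebras there are a bijection $\sigma\colon\D_M\to\D_N$, order isomorphisms $f_p\colon\R_+\to\R_+$ for $p\in\D_M$, an element $y\in N_+^\circ$, and a Jordan isomorphism $J\colon M_E\to N_E$ such that
\[
f(x)=\sum_{p\in\D_M}f_p(x_p)\sigma(p)+U_yJx_E\qquad\mbox{for all }x\in M_+.
\]
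\end{theorem}

\begin{proof}
Let $\sigma$ be as in Lemma~\ref{l:parallel}. Lemma~\ref{l:additive}, applied to $f$ and to $f^{-1}$, shows that $\sigma$ maps $\D_M$ onto $\D_N$. For $p\in\D_M$ the equation $f(tp)=f_p(t)\sigma(p)$ defines an order isomorphism $f_p$ of $\R_+$, and the first formula in \eqref{e:components} gives $f(x)_{\sigma(p)}=f_p(x_p)$. The engaged parts are the sets where all these coordinates vanish, so $f$ maps $(M_E)_+$ onto $(N_E)_+$. The second formula in \eqref{e:components} now gives $f(x)_E=f(x_E)$. Hence
\[
f(x)=\sum_{p\in\D_M}f_p(x_p)\sigma(p)+f(x_E).
\]

Next, let $x,w\in(M_E)_+$, and let $u\le x$ and $v\le w$ be finite sums of extreme vectors. All their terms are multiples of engaged atoms by \eqref{e:components}, so repeated use of Lemma~\ref{l:additive} yields
\[
f(u)+f(v)=f(u+v)\le f(x+w).
\]
By Lemma~\ref{l:spectral}$(ii)$ the elements $f(u)$ have supremum $f(x)$ in $N_+$, and the elements $f(v)$ have supremum $f(w)$. Taking the supremum first over $u$ and then over $v$, we find $f(x)+f(w)\le f(x+w)$. The same inequality for $f^{-1}$, at the points $f(x)$ and $f(w)$, reads $x+w\le f^{-1}(f(x)+f(w))$. Therefore
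\[
f(x+w)=f(x)+f(w).
\]
It follows that $f(tx)=tf(x)$ for rational $t\ge0$, and then for all $t\ge0$, as $f$ preserves the order and $N_+$ is closed. So the restriction of $f$ to $(M_E)_+$ extends to a linear order isomorphism from $M_E$ onto $N_E$. By \eqref{e:linear} it equals $U_bJ$ for some $b\in(N_E)_+^\circ$ and some Jordan isomorphism $J\colon M_E\to N_E$. Adding the unit of $N_D$ to $b$ gives an element $y\in N_+^\circ$ with $U_y=U_b$ on $N_E$.
\end{proof}

This also recovers the characterization of automatic linearity in \cite[Theorem~3.6]{IR}.

\begin{corollary}
Suppose that $M_+$ and $N_+$ are order isomorphic. Then all order isomorphisms between them are linear if and only if $M$ has no central atom.
\end{corollary}

\begin{proof}
If $M$ has no central atom, then $M=M_E$ and Theorem~\ref{t:atomic} applies. If $p$ is a central atom, then replacing the coordinate $x_p$ by $x_p^2$ defines a non-linear order isomorphism $g$ of $M_+$. For an order isomorphism $f\colon M_+\to N_+$, the maps $f$ and $f\circ g$ cannot both be linear.
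\end{proof}

\section{Order isomorphisms on JB-algebras}

\subsection{The atomic part of the bidual}

We recall the standard facts needed to state the second theorem. The bidual $A^{**}$ of a JB-algebra $A$ is a JBW-algebra that contains $A$ as a subalgebra, and its normal states are the states of $A$ \cite[Corollary~2.50]{AS}. The supremum $z_A$ of its atoms is a central projection, and $A_a^{**}:=U_{z_A}A^{**}$ is an atomic JBW-algebra \cite[Lemma~3.42]{AS}. The homomorphism $U_{z_A}$ is isometric on $A$ \cite[Proposition~1]{FR}, and we use it to regard $A$ as a unital subalgebra of $A_a^{**}$. The predual of $A_a^{**}$ is the norm closed span $A'$ of the pure states of $A$ \cite[Corollary~2.11]{RW1}. Thus $\sigma(A_a^{**},A')$ is the $\sigma$-weak topology of $A_a^{**}$, which is the one inherited from $A^{**}$.

By the bipolar theorem $A_+$ is $\sigma$-weakly dense in $A^{**}_+$. Applying the continuous map $U_{z_A}$ shows that $A_+$ is also $\sigma$-weakly dense in $(A_a^{**})_+$.

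\subsection{Linearity of the order isomorphisms}

We finish with \cite[Theorem~4.6]{IR}. By passing to $f^{-1}$, the hypothesis on $A$ may be placed on $B$ instead.

\begin{theorem}[van Imhoff, Roelands]\label{t:jb}
Let $f\colon A_+\to B_+$ be an order isomorphism between cones of JB-algebras, where $A$ has no norm closed ideal of codimension one. The following are equivalent:
\begin{enumerate}[(i)]
\item $f$ is linear;
\item $f$ extends to a homeomorphism $\hat f\colon(A_a^{**})_+\to(B_a^{**})_+$ for the topologies $\sigma(A_a^{**},A')$ and $\sigma(B_a^{**},B')$.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose that $(i)$ holds, and write $f=U_yJ$ as in \eqref{e:linear}. The map $J^{**}\colon A^{**}\to B^{**}$ is a $\sigma$-weak homeomorphism, and it is a Jordan isomorphism by separate continuity of the product. In particular, $J^{**}z_A=z_B$. On $B^{**}$ the map $U_y$ is a linear order isomorphism and a $\sigma$-weak homeomorphism, and it commutes with $U_{z_B}$ because $z_B$ is central. So $T:=U_yJ^{**}$ satisfies $TU_{z_A}=U_{z_B}T$, and its restriction to $(A_a^{**})_+$ is the required extension.

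Suppose that $(ii)$ holds, and let $0\le x\le w$ in $A_a^{**}$. Choose a net $(x_i,d_i)$ in $A_+\times A_+$ that converges $\sigma$-weakly to $(x,w-x)$. As the cone of $B_a^{**}$ is $\sigma$-weakly closed,
\[
\hat f(w)-\hat f(x)=\lim_i\big(f(x_i+d_i)-f(x_i)\big)\ge0 .
\]
The same argument applies to $\hat f^{-1}$, so $\hat f$ is an order isomorphism. If $A_a^{**}$ had a central atom $p$, then $x\mapsto x_p$ would be a bounded unital homomorphism from $A$ onto $\R$, and its kernel would be a norm closed ideal of codimension one. Hence $A_a^{**}$ equals its engaged part. By Theorem~\ref{t:atomic} the map $\hat f$ is linear, and so is $f$.
\end{proof}

\end{document}
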